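# The Bloch–Kato conjecture for GSp(4) in all cohomological weights, without residual hypotheses

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let π be a cuspidal automorphic representation of GSp₄(𝔸) with trivial central character. Assume that π is neither CAP nor endoscopic and that π_∞ is a discrete series. Fix a prime p and an isomorphism ℂ ≅ ℚ̄_p. Let ρ: G_ℚ → GSp(V) be the spin representation over a finite extension E/ℚ_p, normalized so that its similitude is the cyclotomic character χ. Call a prime ℓ *transferable* if π_ℓ has a Jacquet–Langlands transfer to the non-split inner form.

### Previous work

Sweeting [Sw] treats weight (3,3) under three hypotheses:

1. π_p is unramified.
2. ρ̄ is absolutely irreducible and generic.
3. Some ρ̄(Fr_q) has eigenvalues 1, q, α, q/α, with q⁴ ≠ 1 and α ∉ {±1, ±q, q², q⁻¹}.

These force p > 5. Her Theorem A says that L(π,1/2) ≠ 0 implies H¹_f(ℚ,V) = 0, if there is a transferable prime. Her rank-one theorem says that a Kudla cycle with nonzero π-isotypic Abel–Jacobi class forces dim H¹_f = 1. It excludes automorphic inductions from imaginary quadratic and quartic CM fields.

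Loeffler and Zerbes [LZ] prove rank-zero results in more general weights, at good ordinary primes and with large image. Wang [W2] treats symmetric cubes under residual hypotheses. Peng [P] and Corato-Zanarella [CZ] prove analogues over CM fields. Self-dual results in Peng's thesis are announced in [P, §1.2] and [PW]. I have not seen the thesis; the statements in [P, §1.2] concern minimal weight and large p.

### What is new

Call γ ∈ G_ℚ *admissible* if ρ(γ) has eigenvalues 1, ν, α, ν/α, where ν = χ(γ) and

ν² ≠ 1, α ∉ {±1, ±ν, ν², ν⁻¹}.

These are inequalities in characteristic zero. Assume:

**(H)** V is absolutely irreducible and an admissible element exists.

Irreducibility is automatic for p ≥ 5 [We, Theorem 1.1]. Hypotheses 2 and 3 imply (H): take a limit point of the p^{k!}-th powers of Fr_q.

**Theorem A.** Let π have any cohomological weight and a transferable prime. Let p be any prime satisfying (H). If L(π, spin, 1/2) ≠ 0, then H¹_f(ℚ,V) = 0.

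**Theorem B.** Let π have weight (3,3), and let p be any prime satisfying (H). If a Kudla cycle on a GSpin(3,2) Shimura variety has nonzero π-isotypic Abel–Jacobi class, then dim H¹_f(ℚ,V) = 1.

Thus p may be 2, may divide the level and may be non-ordinary, and ρ̄ may be reducible. Theorem B excludes no automorphic inductions.

**Corollary C.** The implication L(π,1/2) ≠ 0 ⇒ H¹_f(ℚ,V) = 0 holds in the following cases.

- (a) Some π_ℓ has type IIa, IVa or XIa in the notation of [RS], and p ∤ 6ℓ. For type IVa, p ≠ ℓ suffices.
- (b) π = Sym³f, where f is a newform of any even weight on Γ₀(N), ℓ ∥ N and p ≠ ℓ.
- (c) π = Sym³A, where A/ℚ is an elliptic curve with non-integral j-invariant, and p is arbitrary.
- (d) π has a transferable prime and is neither an automorphic induction nor a symmetric cube, and p is outside a finite set.

I do not remove the transferable prime or (H).

### Method and credit

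The strategy is that of Bertolini–Darmon [BD], on the threefolds used in [Sw]. There are two main changes. First, we show geometrically that explicit Hecke operators kill the obstructions to level raising. This replaces torsion vanishing theorems and deformation theory. Second, we use special curves with *good* reduction, whose periods are Fourier coefficients of a classical cusp form. Lemma 3.3, the auxiliary primes in §6 and the limit argument at p adapt ideas from [Sw].

The reciprocity laws of [Sw] are not used, and I could not confirm one step in their proof in the March 2025 version. The function φ_q^tot of [Sw, §7.7] equals 1 when x and qy are primitive but proportional modulo q. The lattice count in §7.6 there gives such pairs weight 1−q. With that weight, the integral in §8.4 becomes a multiple of (q²−q) + q(1−q) = 0. Section 6 below replaces this step.

## 2. Notation and quoted results

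Let O ⊂ E be the ring of integers and ϖ a uniformizer. We enlarge E when needed.

For a quaternion algebra B/ℚ, let U be the space of trace-zero Hermitian matrices in M₂(B), with quadratic form x². Put G = GSpin(U). If x = (x₁,x₂) spans a nondegenerate plane with Clifford algebra D, then M₂(B) ≅ D ⊗ C⁺(x^⊥).

All levels K = ∏K_r are neat and satisfy K ∩ 𝔸_f^× = {z ∈ Ẑ^× : z ≡ 1 mod 3}. The centre then acts trivially on all Shimura varieties and sets. The finite set S contains 2, 3, p and all primes where π is ramified or K is not hyperspecial.

Let W be the algebraic representation of SO(U) with the infinitesimal character of π_∞. Let L ⊂ W be a K_p-stable lattice, and put L_m = L/ϖ^m. The same letters denote the associated sheaves. For definite U put

𝒜(K,L) = {φ: G(ℚ)\G(𝔸_f) → L : φ(gk) = k_p⁻¹φ(g) for k ∈ K}.

Let P_r(X) be the Hecke polynomial whose roots are r^{1/2} times the Satake parameters. The standard operator T_{r,2} is r times the sum of these roots, and

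T_{r,1} + (r+1)(r²+1) − (r+1)T_{r,2} = rP_r(1). (2.1)

Frobenius elements are arithmetic. We use the following known results.

**(I1) Classification** [Ar, Is]. The weighted fundamental lemmas assumed in those works are proved in [HD]. Let Π occur discretely on SO(U), with the infinitesimal character of W.

- If its Arthur parameter is non-generic, then for almost all r two Satake parameters have ratio r.
- Otherwise Π has a semisimple symplectic Galois representation V_Π with the same four distinct Hodge–Tate weights as V. It satisfies local–global compatibility and is pure of weight −1 at every prime [BLGGT, Ca].
- If V_Π is irreducible, every member of the global packet, on every SO(U), occurs with multiplicity one.

**(I2) Local parameters** [GT, GTa, CG]. Semisimplified L-parameters are compatible with parabolic induction. This has two consequences.

- Only finitely many Bernstein components have K_p-fixed vectors. So all V_Π with Π_p^{K_p} ≠ 0 become semistable over one finite extension F_p/ℚ_p.
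- If U_q is non-split and Π_q has Iwahori-fixed vectors, then Π_q is a subquotient of an unramified principal series. So Fr_q has an eigenvalue ±1 on V_Π.

**(I3) Congruence relation** [Wed, DHKZ]. Let X be the Shimura threefold of an indefinite U. For almost all r, P_r(Fr_r) kills H^i(X_ℚ̄, (O/ϖ^m)(2)) and H^i(X_ℚ̄, W(2)).

**(I4) Interior cohomology.** The interior cohomology H³_!(X_ℚ̄,W(2)) is a direct sum of spaces Π_f^K ⊗ M_Π with Π discrete. If V_Π is irreducible, then M_Π has dimension four and distinct Hodge–Tate weights. This follows from (I1), Matsushima's formula and the Hodge decomposition [Ta, DLLZ]. The cohomology of W on any open subvariety of X is de Rham [DLLZ].

## 3. Galois-theoretic lemmas

Fix an admissible γ and a stable lattice T ⊂ V. Fix a nonzero γ-invariant vector v ∈ T and a nonzero γ-invariant linear form λ: T → O. Then λ(v) ≠ 0. By Sen's theorem, every open subgroup of ρ(G_ℚ) contains an element with distinct eigenvalues.

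**Lemma 3.1.** Let σ be a continuous semisimple p-adic representation containing ρ.

- (a) The image of σ has a central element acting on V by a scalar of infinite order. The image of ρ contains an open subgroup of the scalars ℤ_p^×.
- (b) If 0 ≠ c ∈ H¹(ℚ,V), then λ(c(γ′)) ≠ 0 for some γ′ ∈ γ·ker σ.

*Proof.* The Lie algebra of the image is reductive, so dχ is nonzero on its centre. The image acts on that centre through a finite group. Averaging and exponentiating gives a central element on which χ has infinite order. It acts on V by a scalar whose square is its similitude. This proves (a).

It follows that H¹(im σ,V) = 0. So c restricts to a nonzero equivariant homomorphism on ker σ, whose image spans V. Now use λ(c(γh)) = λ(c(γ)) + λ(c(h)). ∎

**Lemma 3.2.** Let Γ be a normal subgroup of G_ℚ. If ρ(Γ) is infinite or γ ∈ Γ, then some element of ρ(Γ) does not have eigenvalue 1.

*Proof.* Suppose ρ(Γ) is infinite. The identity component of its Zariski closure is reductive. Under it, V is a sum of conjugate nontrivial irreducible representations of dimension 1, 2 or 4. Such representations have no zero weight, and the claim follows by density.

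Suppose ρ(Γ) is finite. It is centralized by an open subgroup, so it is diagonalizable. Its four characters are conjugate and have a common order d. Admissibility gives d ≥ 4. Four subgroups of index at least four cannot cover a finite group. ∎

**Lemma 3.3.** Let F ⊄ ℚ(ρ) be a quadratic field. Let ρ₁ be attached to a cuspidal newform of weight at least two that has no CM by a subfield of F·ℚ(ρ). Then some γ′ ∈ γ·ker ρ is nontrivial on F and has tr ρ₁(γ′) ≠ 0.

*Proof.* We may assume that γ is nontrivial on F. Put N = ker ρ ∩ G_F. If ρ₁|_N is absolutely irreducible, then ρ₁(N) spans the matrix algebra and we are done.

This holds in the CM case. Indeed, N contains an element that is nontrivial on the CM field, together with all its commutators, and these act irreducibly.

In the non-CM case ρ₁ is irreducible on every open subgroup. By Clifford theory we may therefore assume that ρ₁(N) is scalar. The Lie algebra 𝔥 of the projective image of ρ₁ is then a nonzero semisimple G_ℚ-stable ideal of Lie ρ(G_ℚ).

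If tr ρ₁(γ) = 0, then γ² centralizes 𝔥. Since 1 is a simple eigenvalue of ρ(γ²), the algebra 𝔥 preserves Ev and hence kills it. Thus V^𝔥 is a nonzero proper subrepresentation of V, which is impossible. ∎

**Lemma 3.4.** In (I4), if V_Π is irreducible then M_Π ≅ V_Π.

*Proof.* Replace M_Π by its semisimplification. Let 𝒢 be the Zariski closure of the image on V_Π ⊕ M_Π, and let 𝒯 be a maximal torus. By (I3), each eigenvalue of an element of 𝒢 on M_Π is an eigenvalue on V_Π. So both spaces have the same four distinct weights μ, χ−μ, μ′, χ−μ′.

Every semisimple element is conjugate into the normalizer of 𝒯. It thus suffices to show that an element s of the normalizer fixing a weight μ acts by the same scalar on both μ-lines.

Let b be its scalar in M_Π. For every t ∈ 𝒯, bμ(t) is an eigenvalue of st on V_Π. By irreducibility of 𝒯, it belongs for all t to one s-orbit of weights, and the average of that orbit must be μ. The orbit {μ′, χ−μ′} has average χ/2 ≠ μ. So the orbit is {μ}, as required. ∎

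## 4. The threefold with bad reduction

Call q *n-close to γ* if a chosen Frobenius Fr = Fr_q satisfies ρ(Fr) ≡ ρ(γ) and q ≡ ν modulo ϖⁿ. In §§4–5, U is definite, n is large, and q ∉ S is n-close to γ.

"Bounded" means bounded independently of n, q, S, K^p, the space U away from p, and the exponent m in L_m.

### Geometry

Let U′ have signature (3,2), be non-split at q, and agree with U at the other finite places. Let B′ be its quaternion algebra. Let 𝒳/ℤ_(q) be the PEL scheme of level K^q that classifies abelian fourfolds with an action of a maximal order of B′. The polarization has degree prime to q and induces b ↦ j⁻¹b̄j, where j is a pure quaternion that is a unit at q.

Write X for the generic fibre and X_s for the geometric special fibre. The following facts come from [W1, Oki, RZ, LS] and are collected in [Sw, §§6.2, 6.4, 6.5, 7.2].

**(G1)** The scheme 𝒳 is regular. It is smooth outside a finite set Σ of supersingular points, where its equation is ab−cd = q. Nearby cycles compute H^* and H^*_c of X_ℚ̄. In particular, H^i(X_s) → H^i(X_ℚ̄) is bijective for i ≤ 2 and injective for i = 3.

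**(G2)** A supersingular base point identifies the supersingular locus with G(ℚ)\(𝒩 × G(𝔸_f^q))/K^q. The components of 𝒩 are surfaces Y₊(Λ) and Y₋(Λ), for symplectic lattices Λ ⊂ ℚ_q⁴ that are self-dual up to a scalar. They have these properties.

- Each is isomorphic to the smooth surface ⟨u,u^{(q)}⟩ = 0 of degree q+1 in ℙ³. Its points in Σ are its 𝔽_q-points.
- Components of opposite sign meet it transversally in its isotropic 𝔽_q-lines, one for each line. This incidence is T_{q,2}.
- Components of the same sign meet it transversally, and only in Σ. This incidence is T_{q,1}.
- Each z ∈ Σ lies on q+1 components of each sign. Any two of opposite sign meet in a line through z.
- The endomorphisms of a point of Y_±(Λ) outside Σ preserve Λ.

**(G3)** Let X̃ be the blow-up of X_s in Σ. Its exceptional divisors C_z are copies of ℙ¹×ℙ¹. The strict transforms of the Y₊ cut out lines of one ruling, and those of the Y₋ cut out lines of the other.

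**(G4)** Modulo the centre, Fr exchanges Y₊(Λ) and Y₋(Λ). The element Fr² acts on each as the q²-Frobenius.

Let w be the Atkin–Lehner involution A ↦ A/A[𝔓], where 𝔓 is the maximal ideal of the order at q. It permutes components, lines and singular points as Fr does. Indeed, their actions on Dieudonné modules differ by the semilinear operator that fixes all the lattices Λ.

### Negligible modules

Let 𝕋 be the profinite completion of the O-algebra generated by w and the Hecke operators outside S ∪ {q}. Let θ: 𝕋 → O be the character of π, with θ(w) = 1. The operators in 𝕋 are self-adjoint, since the centre acts trivially.

Call t ∈ 𝕋 *large* if θ(t) has bounded valuation. Call a module *negligible* if a large element kills it.

For g ∈ G_ℚ, let P_g ∈ 𝕋[X] be a cluster point of the P_r as r → ∞ and Fr_r → g. Let τ(g) be the sum of its roots. Then P_g(g) = 0 on the groups in (I3). On each Π with generic parameter, P_g specializes to the characteristic polynomial of g on V_Π. Put P = P_Fr and τ = τ(Fr).

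Fix g₁,…,g₁₆ whose images form a basis of End V, and put Δ = det(τ(g_i g_j)). Fix also a Frobenius element g₀ at a prime other than p where π is unramified. By purity,

t₀ = Δ · Res(P_{g₀}(X), P_{g₀}(χ(g₀)X))

is large. By (I1), t₀ vanishes on Π unless Π has a generic parameter and V_Π is irreducible.

**Lemma 4.1.** The kernels and cokernels of H^i_c → H^i are negligible, for X_ℚ̄ and for X_s, with coefficients L_m or L.

*Proof.* The vanishing cycles have finite support, so it suffices to treat X_ℚ̄. Its Borel–Serre boundary is fibred in 3-tori over locally symmetric spaces for the unique proper Levi subgroup. Hecke operators act on the Leray spectral sequence through the Satake map [NT, §§3–4].

Under this map P_r has a root r^k[z(r)], where z is a central cocharacter of the Levi subgroup. This root acts as 1 if r ≡ 1 modulo a sufficiently divisible integer. Hence P_h(1)⁴ kills the boundary cohomology for every h in the commutator subgroup of G_ℚ.

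That subgroup has infinite image. Otherwise an open subgroup of ρ(G_ℚ) would be central, hence scalar. By Lemma 3.2 we can fix h with P_h(1) large. ∎

**Lemma 4.2.** For i ≠ 3, the groups H^i and H^i_c of X_ℚ̄ are negligible, with coefficients L_m or L.

*Proof.* First take constant coefficients O/ϖ^m, any level at p, and i ≤ 2.

*Weak Lefschetz.* Every non-supersingular point of X_s is ordinary. To see this, grade its isocrystal by ℤ_{q²} ⊂ B′_q. One graded piece is a four-dimensional symplectic isocrystal whose slopes are the original slopes minus 1/2. Its slopes are symmetric and lie in [−1/2,1/2], so they are all 0 or all ±1/2.

Let X* be the normalization in X_s of a Siegel minimal compactification. At a boundary point the division algebra B′ acts on the character space of the toric part, so the toric rank is four. The Hasse invariant therefore vanishes exactly on the supersingular locus. The complement of that locus in X* is thus affine.

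Let Y ⊂ X̃ be the preimage of the supersingular locus. Apply Artin vanishing on the affine complement to the sheaf extended by zero across the boundary. This shows that H^k_Y(X̃) → H^k_c(X̃) is onto for k ≥ 4. By duality, H^i(X̃) → H^i(Y) is injective. Also H^i(X_s) ⊂ H^i(X̃). Hence M = H^i(X_ℚ̄,(O/ϖ^m)(2)) embeds in H^i(Y)(2).

*Frobenius.* The divisor Y is a normal crossings union of three smooth divisors: the two families of strict transforms and the C_z. In the Mayer–Vietoris spectral sequence all H¹ terms vanish. On the H⁰ terms Fr = w.

On the H²(1) terms Fr² = 1. For Y_± this is the theorem that the cohomology of the Hermitian surface is spanned by lines over 𝔽_{q²} [Tate, SK]; the integral cohomology is torsion-free. Therefore

(Fr² − q²)(Fr − q²w) = 0 on M.

We also have P(Fr) = 0. So Fr acts as q on tM, where

t = (1+w)P(−q)P(q²).

Admissibility makes t large. The normal closure of Fr then acts on the Galois module tM through χ.

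By Lemma 3.2, fix a word in conjugates of γ that has no eigenvalue 1. Substitute Fr for γ in this word to get an element g. Then P_g(χ(g)) is large and kills tM.

Hochschild–Serre at a level trivializing L_m now gives the result for L_m and i ≤ 2. Lemma 4.1 and duality give the other cases. The operators do not depend on m, so we can pass to L. ∎

**Lemma 4.3.** The kernel of restriction from H⁴_c(X_s,L_m) to the groups H⁴ of the supersingular components is negligible. The same holds for L.

*Proof.* By duality, and after replacing L by its dual, it suffices to prove that H²(X̃,L_m(1)) is spanned by the components of Y up to a negligible module.

For a class ξ, let a(z) and b(z) be its degrees on the + and − rulings of C_z. Put f_ξ = a−b. This is a section of L_m over Σ, that is, a form on G of paramodular level at q.

If f_ξ = 0, we can add multiples of the C_z to make ξ trivial on every C_z. It then comes from H²(X_s), which is negligible. So it suffices to control f_ξ.

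For φ ∈ 𝒜(K,L_m), let (u_±φ)(z) be the sum of φ over the ± components through z. A combination of the strict transforms with coefficients φ₊, φ₋ has f = u₋φ₋ − u₊φ₊. Define

(Ωf)(z) = Σ_{𝔩∋z} Σ_{z′∈𝔩∩Σ} f(z′),

where 𝔩 runs over the lines Y₊ ∩ Y₋.

Let h_± be the degrees of ξ against the hyperplane classes of the Y_±. The plane z^⊥ cuts Y₊ in the q+1 isotropic lines through z. Therefore, for every z ∈ Y₊ ∩ Σ,

h₊(Y₊) = Σ_{z∈𝔩⊂Y₊} ( deg ξ|_{𝔩̃} + Σ_{z′∈𝔩∩Σ} a(z′) ),

where 𝔩̃ is the strict transform. The same holds for Y₋ with b in place of a. Sum over the components through z and subtract. The terms deg ξ|_{𝔩̃} cancel, leaving

Ωf_ξ = u₊h₊ − u₋h₋. (4.1)

We now compute Ω. In a symplectic ℙ³, an isotropic line not through z contains exactly one point orthogonal to z. Counting with this fact gives

Ωu_± = 2q(q+1)u_± + u_∓T_{q,2}.

Also wu₊ = u₋. In a generic unramified principal series, the images of the spherical vector under u₊ and u₋ span the two-dimensional space of paramodular vectors. By continuity in the Satake parameter, (I1) and (I2) give

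t₀(Ω − q(2q+2−τ))(1−w) = 0. (4.2)

This holds on forms with values in L, hence also on forms with values in L_m.

The element 2q+2−τ is large, because its image under θ is close to (1−α)(1−ν/α). Finally, f_{(1+w)ξ} = (1−w)f_ξ. By (4.1) and (4.2), a large multiple of ξ has the same f as a combination of components. ∎

**Lemma 4.4.**

- (a) There is a large t such that ℋ = tH³(X_ℚ̄,L(2)) is torsion-free and ℋ ⊗ ℚ̄_p is a direct sum of irreducible representations V_Π. This rational space is a Hecke direct summand of both H³ and H³_c.
- (b) There is R ∈ 𝕋[X], with R(1) large, such that R(Fr) kills H³(X_s,L_m(2)).

*Proof.* By Lemma 4.2 the torsion of H³(X_ℚ̄,L) is negligible. Multiply a large annihilator of it by t₀ and by the operator of Lemma 4.1, and let t be the square of this product. The Hecke action on rational interior cohomology is semisimple. So (a) follows from (I4) and Lemma 3.4.

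By (I2), P(−1)P(1) = 0 on ℋ. Put

R₀(X) = P(−1)(P(X)−P(1))/(X−1).

Then R₀(1) is large, and (Fr−1)R₀(Fr) = 0 on ℋ. By Deligne's theorem, H³_c(X_s,W(2)) has weights at most −1, so Fr−1 is injective on it. Hence R₀(Fr) kills tH³(X_s,L(2)).

The cokernel of H³(X_s,L) → H³(X_s,L_m) embeds in the torsion of H⁴(X_s,L). That torsion is negligible by Lemmas 4.1 and 4.3. So a large multiple of R₀ works. ∎

## 5. The reciprocity law

Let x = (x₁,x₂) ∈ U², H = GSpin(x^⊥), g ∈ G(𝔸_f) and η ∈ L^∨. Assume:

- (i) x₁ ⊥ x₂, x₁² is a nonsquare unit at q, and v_q(x₂²) = 1.
- (ii) x^⊥ is anisotropic at some prime other than q.
- (iii) g_q⁻¹x₁ and g_q⁻¹x₂ lie in the self-dual lattice fixed by K_q.
- (iv) η is fixed by g_p⁻¹H(ℚ_p)g_p.

Define the period

Per(φ) = Σ ⟨η, φ(hg)⟩, summed over h ∈ H(ℚ)\H(𝔸_f)/(H(𝔸_f) ∩ gKg⁻¹).

Put T* = Hom(T,O(1)). A class κ ∈ H¹(ℚ,T*/ϖⁿ) has a residue ∂_qκ, which is an Fr-invariant map T → O/ϖⁿ.

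**Proposition 5.1.** Let φ ∈ 𝒜(K,L_n) have the Hecke eigenvalues of π outside S. There is κ ∈ H¹(ℚ,T*/ϖⁿ) with these properties.

- (a) κ is unramified outside S ∪ {q}.
- (b) Over F_p, the extension defined by κ is a subquotient of a lattice in a semistable representation with weights in a fixed interval.
- (c) ∂_qκ(v) = b·Per(φ), where b ∈ O has bounded valuation.

*Proof.* **Step 1: a curve with good reduction.** By the Hasse principle the plane spanned by x embeds in U′. Its Clifford algebra D acts on the symplectic B′-module of the PEL datum. The adjoint involution on D is d ↦ j′⁻¹d̄j′, with j′ = x₁x₂. By (i), D_q is a division algebra and j′ is a uniformizer.

Thus B′_q ⊗ D_q ≅ M₄(ℚ_q). Its simple module is B′_q, and its involution is adjoint for the symmetric form q⁻¹trd(ā j b j′). The maximal order 𝒪 ⊂ B′_q is self-dual for this form. So the lattice 𝒪 ⊗ ℤ_q² defines an unramified PEL datum for B′ ⊗ D.

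Its moduli scheme 𝒵 is a smooth Shimura curve over ℤ_(q), proper by (ii). There is a finite forgetful map 𝒵 → 𝒳, which we translate by g^q. We take the base point in (G2) on the tower of these curves. By Witt's theorem we may assume that its two special endomorphisms are x₁ and x₂.

A regular scheme has no unramified section through a non-smooth point. So 𝒵 avoids Σ. On 𝒵 the q-divisible group is the fourth power of a versal group of height two. The Hasse invariant therefore vanishes to order four at each supersingular point. Hence the local intersection number μ of 𝒵_s with the reduced supersingular divisor satisfies 1 ≤ μ ≤ 4.

The supersingular points of 𝒵_s are uniformized by the double coset space in Per [RZ]. Here H(ℚ_q) is the unit group of a quaternion division algebra. It acts transitively on the lattices Λ stable under x₁ and x₂, with maximal compact stabilizer.

By (G2), every component through the base point corresponds to such a lattice. By (iii), g_q also gives such a lattice. So the class

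D_φ = Σ_h φ(h)(Y₊(h) + Y₋(h))

satisfies

deg⟨η, D_φ|_{𝒵_s}⟩ = μ·Per(φ). (5.1)

**Step 2: intersections in 𝒳.** Pass to a prime-to-q cover on which the components embed. We claim that in the regular fourfold 𝒳,

Y·Y′ = ±#(Σ ∩ Y ∩ Y′),

with sign + exactly when Y and Y′ have the same sign.

Blow up Σ in 𝒳. The exceptional divisors are copies of ℙ³, of multiplicity two in the special fibre. So the normal bundle of X̃ is O(−2ΣC_z). The pullback of Y′ is its strict transform plus a plane in each exceptional divisor over Y′ ∩ Σ.

For each common point z, the plane contributes 1. By (G3), the strict transforms contribute 0 for equal signs and −2 for opposite signs. This proves the claim.

By (G2) and (2.1), we get D_φ·Y_±(h) = q·det(1−ρ(Fr))·φ(h) = 0. Lemma 4.3 now shows that b₁D_φ has zero class in H⁴_c(X_s,L_n(2)), for some b₁ of bounded valuation. Its class in H⁴(𝒳,L_n(2)) is therefore zero, where 𝒳 is now taken over ℤ_q^{ur}.

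**Step 3: level raising.** By the localization sequence, there is y ∈ H³(X_{ℚ_q^{ur}},L_n(2)) with residue b₁D_φ.

The class D_φ is Fr-invariant and is a θ-eigenvector. So (Fr−1)y and (t−θ(t))y, for t ∈ 𝕋, come from H³(𝒳). Their images in H³(X_ℚ̄) lie in H³(X_s), where R(Fr) kills them.

Replace y by a large multiple of R(Fr)y. Its residue is now b₂D_φ, with b₂ of bounded valuation. Its image ȳ ∈ H³(X_ℚ̄,L_n(2)) is a θ-eigenvector fixed by G_{ℚ_q}. Since H⁴(X_ℚ̄,L) is negligible, we may also assume that ȳ lies in the image of ℋ.

**Step 4: a map from T.** Let (Δ_ij) be the adjugate of the matrix (τ(g_i g_j)). By Lemma 4.4(a), every h ∈ G_ℚ satisfies

Δ·h = Σ_{i,j} Δ_ij τ(hg_i) g_j on ℋ.

Apply this to ȳ. It shows that the map u ↦ θ(Δ)uȳ on O[G_ℚ] factors through the order ρ(O[G_ℚ]) ⊂ End V. Call the resulting map J.

Let Q(X) = det(X−ρ(γ))/(X−1). Then Q(ρ(γ)) = d·v⊗λ with d ≠ 0. For a fixed large a, the formula ι(u) = J(ϖ^a d·u⊗λ) defines a Galois map

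ι: T → H³(X_ℚ̄,L_n(2)).

Since ρ(Fr) ≡ ρ(γ) modulo ϖⁿ and Fr fixes ȳ, we have ι(v) = ϖ^a θ(Δ)Q(1)ȳ.

**Step 5: the class.** The vector η is a section of L^∨ on 𝒵. Let z be the resulting cycle on X. By Lemma 4.2 there is a large Hecke operator t that makes tz trivial in H⁴_c(X_ℚ̄,L^∨(2)). Let κ be the image of

AJ(tz) ∈ H¹(ℚ, H³_c(X_ℚ̄,L^∨(2)))

under the dual of ι.

The Hochschild–Serre spectral sequence respects cup products. So the pairing of ȳ with AJ(tz)|_{I_q} is, up to sign, the trace of (ty)|_z in H¹(ℚ_q^{ur},(O/ϖⁿ)(1)) = O/ϖⁿ. Residues commute with pullback to the smooth curve 𝒵 and with its trace map. By (5.1) this pairing is ±θ(t)b₂μ·Per(φ). Together with Step 4, this proves (c).

The dual of ι factors through a lattice ℋ′ in (ℋ ⊗ E)^∨(1). Outside S ∪ {q}, this lattice is unramified and pure of weight −1. So H¹(I_r,ℋ′)^{Fr_r} = 0, which proves (a).

The rational Abel–Jacobi extension is a subquotient of the cohomology of the complement of the support of tz. It is therefore de Rham by (I4). By (I2), ℋ′ ⊗ E is semistable over F_p. A de Rham extension of semistable representations is semistable, which proves (b). ∎

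## 6. Finding nonzero periods

**Lemma 6.1.** Let U_r be split, with self-dual lattice N, and let Π_r be tempered and unramified.

- (a) Π_r is not a quotient of the Schwartz space 𝒮(U_r).
- (b) For ε ∈ ℤ_r^×, let Φ_ε be the characteristic function of
  {x ∈ N² : x₁² ∈ ε(ℤ_r^×)², v_r(det(x_i·x_j)) = 1}.
  If r exceeds an absolute constant, every nonzero SO(U_r) × Mp₄(ℚ_r)-map 𝒮(U_r²) → Π_r ⊗ M is nonzero on Φ_ε.

*Proof.* (a) Otherwise Π_r would be a theta lift from Mp₂. By Kudla's theorem on cuspidal supports [Ku], its Satake parameter would then contain r^{1/2}.

(b) The big theta lift of Π_r to Mp₄ is irreducible, by [GS, Theorems 1.1 and 8.1] and Howe duality. So it suffices to find one SO(U_r)-map to Π_r that does not kill Φ_ε. Take

Φ ↦ ∫ ⟨gΦ, 1_{N²}⟩ g⁻¹v₀ dg,

with v₀ a spherical unit vector. The estimates below also prove convergence. The pairing of the image of Φ_ε with v₀ is

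Σ_{N′} ω(N′)·vol{x ∈ (N∩N′)² : Φ_ε(x) = 1}.

Here N′ runs over self-dual lattices and ω is the spherical function. The term N′ = N equals 1/(2r) + O(r⁻²).

Consider the lattices in relative position (a,b), with a ≥ b ≥ 0. They satisfy [N : N∩N′] = r^{a+b}. By Macdonald's formula, the sum of |ω| over them is O((1+a)⁴ r^{(3a+b)/2}), uniformly in r. So they contribute O((1+a)⁴ r^{−(a+3b)/2}). The terms with b ≥ 1 therefore total O(r⁻²).

If b = 0, the form on N∩N′ has rank at least three modulo r. The Gram determinant is then a nonzero quartic polynomial, so it vanishes modulo r with probability at most 4/r. The terms with a ≥ 1 and b = 0 therefore total O(r^{−3/2}). The main term dominates. ∎

We treat the two theorems together. For a Gram matrix 𝐭 and a K-invariant Φ ∈ 𝒮(U(𝔸_f)²,ℤ), define a(𝐭) as follows.

**Case A.** The space U is definite and ramified at the transferable prime. By (I1), π transfers to a representation Π of SO(U). Let φ ∈ 𝒜(K,L) belong to Π. Let 𝒫 be an equivariant W^∨-valued polynomial in x. Put

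a(𝐭) = Σ_{g∈G(ℚ)\G(𝔸_f)/K} Σ_{(x_i·x_j)=𝐭} Φ(g⁻¹x)⟨𝒫(g_p⁻¹x), φ(g)⟩.

Scale 𝒫 to be L^∨-valued on the relevant part of the support of Φ_p. For nondegenerate 𝐭, Witt's theorem unfolds a(𝐭) into an integral combination of periods Per(φ), with η = 𝒫(g_p⁻¹x) and Φ(g⁻¹x) ≠ 0.

**Case B.** The space U is indefinite, X is its threefold, and Π is the transfer of π in the hypothesis of Theorem B. Since π does not occur in H⁴, we can fix a Hecke operator t that kills H⁴(X_ℚ̄,O(2)) and has θ(t) ≠ 0. For a Hecke- and Galois-equivariant map ψ: H³(X_ℚ̄,O(2)) → T, put

a(𝐭) = ψ_* AJ(t·Z(𝐭,Φ)).

Here Z(𝐭,Φ) is Kudla's cycle. These classes are de Rham by (I4), so by purity they lie in H¹_f(ℚ,V).

**Proposition 6.2.** Put e = 1 in Case A and e = 2 in Case B. Assume the hypothesis of the corresponding theorem. After changing γ by an element of ker ρ, we can choose the data above, positive rationals m and k, a nonzero a₀, and a semisimple σ containing ρ, such that:

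- a(diag(m, kq₁⋯q_e)) → a₀ as distinct primes q_i → ∞ with σ(Fr_{q_i}) → σ(γ);
- m is a nonsquare modulo such primes q_i;
- there is a fixed prime at which x^⊥ is anisotropic for every x in the support of Φ.

*Proof.* In Case A, L(π,1/2) ≠ 0 implies that the theta lift of Π to Mp₄ is nonzero [GJS, Theorem 1.1]. In Case B, Kudla's generating series is modular and equivariant ([BR]; see [Sw, §3.5]), and its Π-part is nonzero by hypothesis. In both cases Lemma 6.1(b) lets us replace Φ_r by Φ_ε at large primes r without losing nonvanishing.

The field ℚ(ρ) has finitely many quadratic subfields. Choose a large prime r₁ whose Frobenius acts on them as complex conjugation. Choose a second large prime r₂ that splits in all of them. Use ε = 1 at r₁ and a nonsquare ε at r₂. The choice at r₂ gives the anisotropy.

We obtain a nondegenerate 𝐭 with a(𝐭) ≠ 0. In Case A this uses strong approximation, and the density of polynomials times Gaussians at infinity.

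Replace x₂ by x₂ − (𝐭₁₂/𝐭₁₁)x₁. This does not change Φ at r₁ or r₂, so we may assume 𝐭 = diag(m,k₀). Then m is a square unit at r₁ and a nonsquare unit at r₂, and v_{r₁}(k₀) = 1. Now restore the spherical function at r₁, which does not change a(𝐭).

In Case A, restrict 𝒫 to the variety x₁² = m, x₁·x₂ = 0, and decompose it into harmonics in x₂ ∈ x₁^⊥. We may then assume that it is harmonic and homogeneous of some degree d. In Case B put d = 0.

Consider the series

f(z) = Σ_k a(diag(m,k)) e^{2πikz}.

It is a modular form of weight d+2 and level prime to r₁. In Case A it is a finite sum of quaternary theta series. In Case B it comes from generating series of special divisors on the surfaces attached to x₁^⊥ [Bo, YZZ].

The form f is cuspidal. This is clear for d > 0. For d = 0, its constant terms are values of G(𝔸_f)-equivariant maps from 𝒮(U(𝔸_f)) to sums of copies of Π_f. These vanish by Lemma 6.1(a).

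Rescale z so that f is a form on some Γ₁(N), with r₁ ∤ N. Write f = Σf_i according to distinct Hecke eigensystems, with Galois representations ρ_i. For a good prime r at which k is a unit,

a_{kr}(f) = Σ_i tr ρ_i(Fr_r)·a_k(f_i). (6.1)

Since a_{k₀}(f) ≠ 0, there is a nonzero component f₁ with tr ρ₁(Fr_{r₁}) ≠ 0.

Put F = ℚ(√m). The choice of r₂ gives F ⊄ ℚ(ρ). The prime r₁ is inert in every imaginary quadratic subfield of F·ℚ(ρ). So f₁ has no CM by such a field.

By Lemma 3.3 we may assume that γ is nontrivial on F and that tr ρ₁(γ) ≠ 0. Then Σ_i (tr ρ_i(γ))^e f_i is a nonzero cusp form. Let a₀ be a nonzero coefficient of it, of index k. Let σ be the sum of ρ, the ρ_i and the character of F. The limit follows by applying (6.1) e times. ∎

## 7. Proof of Theorem A

**Lemma 7.1.** Let c ∈ H¹_f(ℚ,V) and γ′ ∈ γ·ker ρ. Suppose that for each large n we have a prime q that is n-close to γ, with Fr_q → γ′. Suppose that classes κ_n satisfy Proposition 5.1(a) and (b), and that ∂_qκ_n(v) has bounded valuation.

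The set S may vary with n. In that case assume that a fixed integral multiple of c is trivial modulo ϖⁿ at all primes of S outside a fixed finite set. Then λ(c(γ′)) = 0.

*Proof.* Purity gives H¹(ℚ_r,V) = 0 for r ≠ p. After scaling, c lies in H¹(ℚ,T) and is trivial modulo ϖⁿ at every prime of S other than p. Global reciprocity gives

⟨c,κ_n⟩_q + ⟨c,κ_n⟩_p = 0 in O/ϖⁿ.

Pass to a subsequence along which the restrictions of κ_n at p converge to a class κ_∞ ∈ H¹(ℚ_p,T*). Liu's theorem [Liu] says that a lattice is semistable if all its finite quotients are torsion semistable with bounded weights. Hence κ_∞ lies in H¹_g.

By purity H¹_f(ℚ_p,V) = H¹_e(ℚ_p,V), and this space is orthogonal to H¹_g [BK, Proposition 3.8]. So the term at p tends to zero.

The term at q is ±∂_qκ_n(c(Fr_q)), and it must also tend to zero. A fixed nonzero multiple of λ(v)c(γ′) − λ(c(γ′))v lies in (γ−1)T, which ∂_qκ_n kills. Therefore λ(c(γ′))·∂_qκ_n(v) → 0. ∎

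Now suppose that 0 ≠ c ∈ H¹_f(ℚ,V). Apply Proposition 6.2 in Case A. By Lemma 3.1(b), choose γ′ ∈ γ·ker σ with λ(c(γ′)) ≠ 0. By Chebotarev, choose primes q → ∞ that are n-close to γ and have Fr_q → γ′.

Then a(diag(m,kq)) has bounded valuation. So one of the periods in its expansion has bounded valuation, and its data satisfy (i)–(iv). Proposition 5.1 produces classes that contradict Lemma 7.1. ∎

## 8. Proof of Theorem B

Apply Proposition 6.2 in Case B. It gives 0 ≠ a₀ ∈ H¹_f(ℚ,V). Choose γ₁ ∈ γ·ker σ with λ(a₀(γ₁)) ≠ 0.

Suppose that dim H¹_f ≥ 2. Then there is a nonzero Selmer class c with λ(c(γ₁)) = 0. Scale it so that c(γ₁) ∈ (γ−1)T. Choose γ₂ ∈ γ·ker σ with λ(c(γ₂)) ≠ 0.

For each n take distinct large primes q₁ and q₂, both n-close to γ, with Fr_{q_i} → γ_i. We can arrange that c is trivial at q₁ modulo ϖⁿ.

For a one-cycle C on X over 𝔽_{q₁²}, put

β(C) = λ( ψ_*AJ(tC)(Fr_{q₁}²) ) ∈ O/ϖⁿ.

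The supersingular locus at q₁ is a union of projective lines defined over 𝔽_{q₁²}. They are indexed by the Shimura set of the definite space U^♭ that differs from U at q₁ and ∞ ([KR, §4], [Sw, §10.3]). So β restricts to a form modulo ϖⁿ on that set. It has the eigenvalues of π outside S ∪ {q₁}.

The value of λ on a(diag(m,kq₁q₂))(Fr_{q₁}²) has bounded valuation, because it tends to 2λ(a₀(γ₁)). Kudla's cycle is an integral combination of Shimura curves Z(x,g), with g⁻¹x integral at q₁ and q₂. Abel–Jacobi maps commute with specialization. So β has bounded valuation on the special fibre of one of these curves.

At q₁, the endomorphisms x₁ and x₂ generate the maximal order of a quaternion division algebra. So this curve has the Drinfeld model, which maps to the model of X by forgetting endomorphisms. Its special fibre consists of supersingular lines. By the Čerednik–Drinfeld theorem [BC], it is uniformized by H = GSpin(x^⊥ ⊂ U^♭), compatibly with the uniformization of the supersingular locus of X.

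The group H(ℚ_{q₁}) has two orbits on the components of the Drinfeld space, with compact open stabilizers. Hence β of the special fibre is an integral combination of periods Per(β), for elements that agree with g away from q₁. One of these periods has bounded valuation.

Apply Proposition 5.1 to U^♭, β and q₂. Its constants do not depend on q₁. Lemma 7.1 gives λ(c(γ₂)) = 0, a contradiction. ∎

## 9. Proof of Corollary C

(a) These three types are transferable. For IIa and XIa, a power of Fr_ℓ has eigenvalues 1, ν, α, ν/α, with ν > 1 and complex absolute value |α| = √ν. So it is admissible.

For IVa the local representation is indecomposable, so V is absolutely irreducible. Sufficiently divisible powers of Fr_ℓ have eigenvalues z⁻¹, 1, z, z², and by Lemma 3.1(a) the scalar z lies in the image. The product has eigenvalues 1, z, z², z³ and is admissible.

(b) The symmetric cube [KS] has type IVa at ℓ.

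(c) A prime of potentially multiplicative reduction is transferable. By Serre's open image theorem, V is absolutely irreducible, and the image on the Tate module contains diag(z,z²) for some z of infinite order. This element acts on V with eigenvalues 1, z, z², z³.

(d) For almost all p the residual image contains Sp₄(𝔽_p) [We, Theorem 1.2]. Its transvections then generate a group Sp₄(𝔽) for a finite field 𝔽 [ADW], whose normalizer is 𝔽̄_p^×·GSp₄(𝔽). Since similitudes lie in 𝔽_p^×, the squares of elements of the image lie in GSp₄(𝔽). The image therefore contains every element of GSp₄(𝔽_p) with square similitude. For large p one of these satisfies hypothesis 3, so (H) holds. ∎
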